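\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\J{\mathcal{J}}
\def\Ham{\operatorname{Ham}}
\def\Symp{\operatorname{Symp}}
\def\id{\mathrm{id}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Cyclic persistence and distortion]{Cyclic persistence and distortion of\\ Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian diffeomorphism group of a closed symplectic manifold with vanishing real first Chern class has no distorted elements. This covers K3 surfaces and tori of every dimension, with any symplectic form. As a consequence, irreducible non-uniform lattices of higher rank, such as $SL_3(\Z)$, have no non-trivial Hamiltonian action on these manifolds. The theorem extends L.~Polterovich's results on manifolds with $\pi_2=0$, and for tori it improves his square-root bound on word length to the optimal linear one. The main tool is an inequality between spectral invariants and bar lengths, which comes from the $\Z/p$ rotation of the Floer complex of a $p$-th iterate over a Novikov field. The same inequality gives a lower bound on word length that survives small perturbations in Hofer's metric.
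\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Distortion in groups of symplectic diffeomorphisms was studied by Polterovich in \cite{Pol02}, in connection with Zimmer's program on actions of lattices. We begin with some definitions.

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$ with a fixed Riemannian metric. A Hamiltonian $H\colon \R/\Z\times M\to\R$ has a time-one map $\phi_H$, and these maps form the group $\Ham(M,\omega)$. Hofer's norm $\|\phi\|_{\rm Hof}$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ generating $\phi$. The associated bi-invariant metric is denoted by $d_{\rm Hof}$.

\begin{dfn}
An element $g$ of a group is \emph{distorted} if it is not the identity and lies in a finitely generated subgroup whose word length satisfies $|g^N|/N\to0$. In particular, non-trivial elements of finite order count as distorted.
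\end{dfn}

All word lengths in $\Ham(M,\omega)$ can be bounded from below by a single function.

\begin{dfn}
Put $\|H\|_2=\int_0^1\|H_t\|_{C^2}\,dt$ and
\[ \ell(\phi)=\inf\{\|H\|_2 \mid \phi_H=\phi\}. \]
\end{dfn}

Concatenating and reversing Hamiltonians gives $\ell(\phi\psi)\le\ell(\phi)+\ell(\psi)$ and $\ell(\phi^{-1})=\ell(\phi)$. Clearly $\|\phi\|_{\rm Hof}\le2\ell(\phi)$. On any finitely generated subgroup, $\ell$ is at most a constant times the word length.

Suppose that $\pi_2(M)=0$ and $\phi\ne\id$. Polterovich \cite{Pol02} bounds the word length of $\phi^N$ from below in terms of the growth of primitives of $\omega$ on the universal cover. The bound is linear if there is a bounded primitive, and it is of order $\sqrt N$ on the standard torus $T^{2n}$. He deduces that non-uniform higher rank lattices act trivially when the primitives grow slowly enough. Another proof in the bounded case is given in \cite{GK11}. Surfaces, including $T^2$ and $S^2$, were treated by Franks and Handel \cite{FH06} with two-dimensional methods. The solution of Zimmer's conjecture for $SL_m(\Z)$ in \cite{BFH20} concerns manifolds of dimension less than $m$.

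These results say nothing about actions of $SL_3(\Z)$ on a K3 surface. They also allow the center of a Heisenberg group, whose powers have length about $\sqrt N$, to act non-trivially on $T^4$. To our knowledge the following has remained open.

\begin{problem}\label{problem}
Suppose $c_1(M)=0$ in $H^2(M;\R)$. Can $\Ham(M,\omega)$ contain a distorted element? Can a non-uniform higher rank lattice act non-trivially on $M$ by Hamiltonian diffeomorphisms?
\end{problem}

We answer both questions in the negative, for a larger class of manifolds. Fix a compatible almost complex structure and a Hermitian connection on $TM$, and let $\rho$ be the resulting Chern form representing $c_1$.

\begin{dfn}\label{dfn-adm}
A pair of real numbers $a,b\ge0$, not both zero, is \emph{admissible} if the form $\eta=a\omega+b\rho$ vanishes on $\pi_2(M)$. The \emph{filling function} of the pair is
\[ D(r)=\sup\left\{\Big|\int_{D^2}v^*\eta\Big| \;\middle|\; v\colon D^2\to M,\ \operatorname{length}(v|_{\partial D^2})\le r\right\}. \]
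\end{dfn}

The function $D$ is non-decreasing. It is finite because $\eta$ has a primitive on the universal cover. An admissible pair exists exactly when no class $A\in\pi_2(M)$ has both $\omega(A)>0$ and $c_1(A)>0$. This is the class of manifolds for which the Conley conjecture is proved in \cite{GG19}.

\begin{ex}
We have $D(r)=O(r)$ whenever $\eta$ is exact. This holds with $(a,b)=(0,1)$ if $c_1=0$ in $H^2(M;\R)$, for example on tori, nilmanifolds and Calabi--Yau manifolds with any symplectic form. It holds with $(a,b)=(\kappa,1)$ if $c_1=-\kappa[\omega]$ with $\kappa>0$. We also have $D(r)=O(r)$ for any admissible pair if $\pi_1(M)$ is finite or word hyperbolic.
\end{ex}

Our main result is the following.

\begin{theorem}\label{main}
Let $(a,b)$ be an admissible pair for $(M,\omega)$, and let $\phi\in\Ham(M,\omega)$ be different from the identity.
\begin{itemize}
\item[(1)] If $D(r)=O(r)$, then $\inf_{N\ge1}\ell(\phi^N)/N>0$.
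\item[(2)] If $\log(1+D(r))=o(r)$, then $\ell(\phi^N)/\log N\to\infty$.
\end{itemize}
\end{theorem}

This has the following consequences for subgroups. Together they solve Problem \ref{problem}.

\begin{cor}\label{cor-dist}
If there is an admissible pair with $D(r)=O(r)$, then $\Ham(M,\omega)$ has no distorted elements, and all its nilpotent subgroups are abelian.
\end{cor}

\begin{cor}\label{cor-lattice}
Suppose there is an admissible pair with $\log(1+D(r))=o(r)$. Let $\Gamma$ be an irreducible non-uniform lattice in a connected semisimple real Lie group with finite center, no compact factors and real rank at least two. Then every homomorphism $\Gamma\to\Ham(M,\omega)$ is trivial, and every homomorphism $\Gamma\to\Symp_0(M,\omega)$ has finite image.
\end{cor}

The obstruction we construct is Lipschitz in Hofer's metric. It therefore also keeps the iterates of $\phi$ away from short words.

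\begin{theorem}\label{robust}
Suppose $(0,1)$ is admissible with $D(r)=O(r)$, and let $\phi\ne\id$. There are $\delta,\epsilon>0$ such that, for every sufficiently large prime $p$ and every $\psi\in\Ham(M,\omega)$,
\[ d_{\rm Hof}(\phi^p,\psi)\le\delta\quad\Longrightarrow\quad(\ell(\psi)+1)\,\|\psi\|_{\rm Hof}\ge\epsilon p. \]
\end{theorem}

Thus $\ell(\psi)$ is at least of order $\sqrt p$. It is at least of order $p$ if the iterates of $\phi$ are bounded in Hofer's norm.

\begin{remark}
The linear action of $SL_n(\Z)$ on $T^{2n}$ shows that $\Symp_0$ cannot be replaced by $\Symp$ in Corollary \ref{cor-lattice}. Rotations of $S^2$ show that Theorem \ref{main} needs some hypothesis on spherical classes. We prove nothing about uniform lattices, or about manifolds without an admissible pair, such as $\mathbb{C}P^n$.
\end{remark}

\subsection{Outline of the paper and summary of results}

The setting is close to that of J.~Zhang \cite{Zha19}, which builds on \cite{PS16} and \cite{UZ16}. There, loop rotation acts on the Floer complex of a $p$-th iterate over a Novikov field. The action is analyzed by singular value decomposition and by reduction to filtration level zero. The result is a constraint on bar lengths that is stable in Hofer's metric. In \cite{Zha19} this constraint obstructs the existence of $p$-th roots. We apply the equivariant pair-of-pants product, along with these two algebraic tools, to an actual $p$-th power and read off the \emph{degrees} in which bars must occur. The scheme is
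\[
\boxed{\begin{array}{c}\text{rotation on}\\ CF(H^{(p)})\end{array}}\longrightarrow
\boxed{\begin{array}{c}\text{bars in}\\ \text{degrees}\ge n\end{array}}\longrightarrow
\boxed{\begin{array}{c}\text{non-zero}\\ \text{mean index}\end{array}}\longrightarrow
\boxed{\begin{array}{c}\text{growth}\\ \text{of }\ell\end{array}}
\]

\subsubsection{Rotation and bar lengths}

Write $H^{(k)}(t,x)=kH(kt,x)$ and $\bar H(t,x)=-H(-t,x)$. These generate $\phi_H^k$ and $\phi_H^{-1}$. Let $c(H)$ be the spectral invariant of the fundamental class, and put $\gamma(H)=c(H)+c(\bar H)$. When $c_1$ vanishes on $\pi_2(M)$, the Floer complex is $\Z$-graded and its homology lies in degrees from $-n$ to $n$. In that case $\beta_j(H)$ denotes the length of the longest finite bar in degree $j$, or $0$ if there is none. These notions are recalled in Section \ref{prelim}.

\begin{dfn}
An odd prime $p$ is \emph{good} for $H$ if no non-contractible $1$-periodic orbit of $H$ has a contractible $p$-th iterate.
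\end{dfn}

The $1$-periodic orbits of $H$ have bounded length, so they lie in finitely many free homotopy classes. Hence all but finitely many primes are good. A prime that is good for $H$ is also good for $\bar H$ and for all Hamiltonians sufficiently $C^2$-close to $H$.

\begin{prop}\label{ineq}
Suppose $c_1$ vanishes on $\pi_2(M)$, and let $p$ be good for $H$. With coefficients in $\F_p$,
\[ p\,c(H)\le c(H^{(p)})+\sum_{j\ge n}\beta_j(H^{(p)}). \]
The sum has finitely many non-zero terms.
\end{prop}

The triangle inequality gives $c(H^{(p)})\le p\,c(H)$. The proposition says that any loss in this inequality is accounted for by bars in degrees at least $n$. It is proved in Section \ref{sec-ineq}.

\subsubsection{The spread}

Fix an admissible pair. For a contractible $1$-periodic orbit $x$ of $H$ with a capping $\bar x$, let $\A_H(\bar x)$ be the action and $\Delta_H(\bar x)$ the mean index. The number
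\[ \J_H(x)=a\,\A_H(\bar x)+\frac b2\,\Delta_H(\bar x) \]
does not depend on the capping.

\begin{dfn}
The \emph{spread} of $H$ is $S(H)=\max\J_H-\min\J_H$, where the extrema are taken over all contractible $1$-periodic orbits.
\end{dfn}

The next proposition is proved in Section \ref{sec-spread}.

\begin{prop}\label{spread}
The spread has the following properties.
\begin{itemize}
\item[(1)] It depends only on $\phi=\phi_H$, and $S(\phi^m)\ge m\,S(\phi)$ for $m\ge1$.
\item[(2)] There is a constant $C$, independent of $H$ and $x$, such that
\[ |\J_H(x)|\le D(C\|H\|_2)+C\|H\|_2+C. \]
\item[(3)] There are contractible $1$-periodic orbits $x,y$ of $H$ with
\[ \J_H(x)\ge a\,c(H),\qquad \J_H(y)\le-a\,c(\bar H), \]
where the spectral invariants are taken over $\Q$.
\end{itemize}
\end{prop}

Combining the two propositions, we obtain the following statement in Section \ref{sec-pos}.

\begin{prop}\label{positive}
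If $\phi\ne\id$ and $\ell(\phi^N)/N\to0$, then $S(\phi^k)>0$ for some $k\ge1$.
\end{prop}

The main theorem now follows.

\begin{proof}[Proof of Theorem \ref{main}]
If $\inf\ell(\phi^N)/N>0$, both conclusions hold. Otherwise $\ell(\phi^N)/N\to0$ by subadditivity. By Proposition \ref{positive}, $s=S(\phi^k)>0$ for some $k$.

Given $N$, put $m=\lceil N/k\rceil$. Then $\ell(\phi^{mk})\le\ell(\phi^N)+k\ell(\phi)$. By Proposition \ref{spread}(1) and (2), there is a constant $C'$ independent of $N$ with
\[ \frac{sN}{k}\le S(\phi^{mk})\le2D\big(C'\ell(\phi^N)+C'\big)+C'\ell(\phi^N)+C'. \]
Since $\ell(\phi^N)=o(N)$, for all large $N$ we get
\begin{equation}\label{fill}
D\big(C'\ell(\phi^N)+C'\big)\ge\frac{sN}{4k}.
\end{equation}
If $D(r)=O(r)$, this contradicts $\ell(\phi^N)=o(N)$, which proves (1). If $\log(1+D(r))=o(r)$, taking logarithms in \eqref{fill} proves (2).
\end{proof}

Theorem \ref{robust} is proved in Section \ref{sec-pos}, and the two corollaries in Section \ref{sec-groups}.

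\subsubsection{Relation to other work}

For $a>0$ the proof is Polterovich's, with the action replaced by the augmented action of Ginzburg and G\"urel (see \cite{GG19}). The essential new case is $a=0$. There the action can be changed freely by recapping, and one has to produce orbits with non-zero mean index.

Elements of finite order were excluded on Calabi--Yau and negative monotone manifolds by Atallah and Shelukhin \cite{AS23}. The equivariant pair-of-pants product is due to Seidel \cite{Sei15} and Shelukhin--Zhao \cite{ShZ21}. The fact that it multiplies filtration levels by $p$ is used in \cite{She20,CGG22,BSWX26}, and we include the short argument we need. Its use together with boundary depth goes back to Shelukhin \cite{She22,She24}. When the sum in Proposition \ref{ineq} vanishes for degree reasons, only the non-equivariant component of the product is visible. That case is close to the theory of symplectically degenerate maxima \cite{Hin09,Gin10}, although we do not assume that periodic orbits are isolated. Theorem \ref{robust} uses the full inequality.

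\section{Preliminaries on Hamiltonian Floer theory}\label{prelim}

A capped orbit $\bar x=(x,v)$ of $H$ has action
\[ \A_H(\bar x)=-\int_{D^2}v^*\omega+\int_0^1H(t,x(t))\,dt. \]
The Conley--Zehnder index $\mu$ is normalized so that a non-degenerate maximum of a $C^2$-small autonomous Hamiltonian, with the constant capping, has index $n$. Attaching a sphere $A$ to the capping lowers $\A_H$ by $\omega(A)$, and lowers $\mu$ and $\Delta_H$ by $2c_1(A)$. The mean index is continuous in the linearized flow, and $|\mu-\Delta_H|\le n$ for non-degenerate orbits \cite{SZ92}. Action and mean index are multiplied by $k$ under $k$-fold iteration. Both change sign when an orbit of $H$ is reversed to give an orbit of $\bar H$.

Spectral invariants are defined over $\Q$ for every closed $M$. They are also defined over any field when $c_1$ vanishes on $\pi_2(M)$, since $M$ is then semipositive. We use the following standard facts \cite{Oh05,Ush08,MS12}.
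\begin{itemize}
\item[(F1)] If $H$ is non-degenerate, $c(H)$ is the action of a capped orbit of index $n$.
\item[(F2)] $c$ is continuous for the uniform norm on Hamiltonians, and $\gamma(H)\le\int_0^1(\max H_t-\min H_t)\,dt$.
\item[(F3)] For each $\phi\ne\id$ there is $\gamma_0>0$ such that $\gamma(H)\ge\gamma_0$ for every $H$ generating $\phi$ and every coefficient field.
\end{itemize}
For (F3), take a non-zero $C^2$-small function $F\ge0$ supported in a ball displaced by $\phi$. The energy--capacity inequality gives $\max F=c(F)\le\gamma(H)$; see \cite{Ush10}. This argument does not depend on the field.

Two Hamiltonians $H,K$ with the same time-one map differ by a loop in $\Ham(M,\omega)$. Such a loop has contractible orbits, so it lifts to a self-map of the space of capped loops \cite{Sei97,MS12}. This gives:
\begin{itemize}
\item[(F4)] There is a bijection between the capped orbits of $H$ and of $K$ which shifts all actions by one constant, and all indices and mean indices by another.
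\end{itemize}

\emph{For the rest of this section, $c_1$ vanishes on $\pi_2(M)$.} Let $\Lambda$ be the Novikov field over $\F_p$ with arbitrary real exponents, and let $\nu$ be its valuation. A \emph{Floer-type complex} in the sense of \cite{UZ16} is a $\Z$-graded complex over $\Lambda$ with a filtration function $\A$ that the differential does not increase. Each degree has a finite \emph{orthogonal} basis $\{x_i\}$, meaning that
\[ \A\Big(\sum\lambda_ix_i\Big)=\max_i\big(\A(x_i)-\nu(\lambda_i)\big). \]
A map is \emph{filtered} if it does not increase $\A$. The \emph{level} of a homology class is the infimum of $\A$ over its representatives.

\begin{theorem}[Singular value decomposition {\cite{UZ16}}]\label{svd}
Every Floer-type complex is an orthogonal direct sum of complexes of the forms $\Lambda\langle x\rangle$ and $\Lambda\langle y\rangle\to\Lambda\langle x\rangle$ with $\partial y=x$.
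\end{theorem}

A summand of the second kind is a finite bar of length $\A(y)-\A(x)\ge0$, in the degree of $x$. It follows that every boundary $w$ of degree $j$ has a primitive $w'$ with
\begin{equation}\label{depth}
\A(w')\le\A(w)+\beta_j .
\end{equation}

For non-degenerate $H$, the contractible orbits generate a finite-dimensional Floer-type complex $CF(H)$. Its homology is
\begin{equation}\label{hf}
HF_j(H)\cong H_{j+n}(M;\F_p)\otimes\Lambda
\end{equation}
by \cite{HS95}, and $c(H)$ is the level of $[M]\in HF_n(H)$. Continuation maps show that $\beta_j$ is Lipschitz in $H$ for the Hofer norm \cite{Ush13,UZ16}. So $\beta_j$ extends continuously to degenerate Hamiltonians.

\begin{lemma}\label{descend}
The numbers $\gamma(H)$ and $\beta_j(H)$ depend only on $\phi_H$. They satisfy
\[ \gamma(\phi)\le\gamma(\psi)+d_{\rm Hof}(\phi,\psi),\qquad |\beta_j(\phi)-\beta_j(\psi)|\le2\,d_{\rm Hof}(\phi,\psi), \]
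and they vanish at the identity.
\end{lemma}

\begin{proof}
By continuity we may assume non-degeneracy. The bijection in (F4) gives an isomorphism of Floer complexes which shifts degrees and filtrations by constants \cite{Sei97,Ush13}. By \eqref{hf} the degree shift is zero, so each $\beta_j$ is unchanged. On homology the isomorphism is multiplication by the Seidel element. This element lies in the top degree of quantum homology, so it equals $\lambda[M]$ for some non-zero $\lambda\in\Lambda$. The inverse loop has Seidel element $\lambda^{-1}[M]$ and the opposite action shift. Hence $c(H)$ and $c(\bar H)$ change by opposite amounts, and $\gamma$ is unchanged. The remaining claims are the usual continuation estimates.
\end{proof}

\begin{lemma}\label{vanish}
Let $m$ be an integer. If every contractible $1$-periodic orbit of $H$ has mean index less than $m+1$, then $\beta_j(H)=0$ for all $j\ge n+m$.
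\end{lemma}

\begin{proof}
By compactness, the hypothesis holds for every $H'$ that is sufficiently $C^2$-close to $H$. If $H'$ is non-degenerate, all its indices are at most $n+m$. So $CF_{j+1}(H')=0$ and $\beta_j(H')=0$ for $j\ge n+m$. Now let $H'\to H$.
\end{proof}

Finally we recall the equivariant theory. Let $p$ be odd and put $R=\F_p[u]\otimes\bigwedge[\theta]$, with basis $e_{2i}=u^i$, $e_{2i+1}=u^i\theta$. For a filtered complex $V$, give $ve_i\in V\otimes R$ the total degree $\deg v-i$, and put $\A(\sum v_ie_i)=\max\A(v_i)$. If $\Z/p$ acts on $V$ with generator $\sigma$, then $V\otimes R$ has the differential
\[
ve_i\longmapsto(-1)^i(\partial v)e_i+\begin{cases}(\sigma-1)v\,e_{i+1},& i\text{ even},\\ (1+\sigma+\dots+\sigma^{p-1})v\,e_{i+1},& i\text{ odd}.\end{cases}
\]
We apply this to $V=CF(H)^{\otimes p}$, with the cyclic permutation of the factors and with degrees lowered by $(p-1)n$. Tensor products of orthogonal bases are declared orthogonal.

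As in \cite{Zha19}, the \emph{reduction to level zero} of a Floer-type complex $V$ is the complex
\[ [V]=\{\A\le0\}/\{\A<0\} \]
of $\F_p$-vector spaces. A filtered chain map $f$ has a reduction $[f]$.

\begin{theorem}\label{package}
Suppose $H$ and $H^{(p)}$ are non-degenerate and $p$ is good for $H$.
\begin{itemize}
\item[(a)] Loop rotation defines a filtered $\Lambda[u]$-linear differential on $CF(H^{(p)})\otimes R$ of the form
\[ \partial_{eq}(ye_i)=\pm(\partial y)e_i+\sum_{r\ge1}(\partial_{i,r}y)\,e_{i+r}, \]
where $\partial_{i,r}$ raises the Floer degree by $r-1$.
\item[(b)] There is a filtered $\Lambda[u]$-linear chain map of degree zero
\[ P\colon CF(H)^{\otimes p}\otimes R\longrightarrow CF(H^{(p)})\otimes R \]
whose component from $e_0$ to $e_0$ is the $p$-fold pair-of-pants product.
\item[(c)] After $u$ is inverted, $[P]$ is a quasi-isomorphism.
\end{itemize}
\end{theorem}

The constructions in (a) and (b) are those of \cite{Sei15,ShZ21}. They are carried out for semipositive manifolds in \cite{Sug21} and for all closed manifolds in \cite{BX26}. We have rewritten them in homological conventions. Statement (c) is the local invertibility theorem of \cite{ShZ21}. Indeed, both reductions split into local pieces, and the pieces on which $\Z/p$ acts freely become acyclic when $u$ is inverted. Since $p$ is good, the remaining pieces on both sides are indexed by the contractible $1$-periodic orbits $x$ of $H$. On these, $[P]$ sends $x^{\otimes p}$ to a non-zero multiple of the $p$-th iterate of $x$ times a power of $u$.

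Both complexes in (b) are still of Floer type after $u$ is inverted, because $CF(H)$ and $CF(H^{(p)})$ are finite-dimensional. We call them the \emph{Tate complexes}.

\section{Proof of Proposition \ref{ineq}}\label{sec-ineq}

Until Subsection \ref{ssec-end}, we assume that $H$ and $H^{(p)}$ are non-degenerate. We estimate the level of one equivariant class from below and from above.

\subsection{Reduction to level zero}

\begin{lemma}\label{isometry}
Let $f\colon V\to V'$ be a filtered chain map of Floer-type complexes such that $[f]$ is a quasi-isomorphism. Then $f$ preserves the level of every homology class.
\end{lemma}

\begin{proof}
Filter the mapping cone of $f$ by the maximum of the filtrations of its two components. It is a Floer-type complex. Its reduction is the cone of $[f]$, which is acyclic.

Decompose the cone by Theorem \ref{svd}. All real exponents are allowed in $\Lambda$, so each generator can be rescaled to level zero. Hence a summand $\Lambda\langle x\rangle$, or a bar of positive length, would contribute non-zero homology to the reduction. So every summand is a bar of length zero. It follows that the cone and all its subcomplexes $\{\A\le t\}$ are acyclic. Thus $f$ induces isomorphisms on the total homology and on the homology of every sublevel complex, compatibly with the inclusions. This proves the lemma.
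\end{proof}

\subsection{The lower bound}

Decompose $CF(H)$ by Theorem \ref{svd}. By \eqref{hf} there is exactly one summand $\Lambda\langle z\rangle$ in degree $n$. Rescale $z$ so that it represents $[M]$. By orthogonality, $\A(z)=c(H)$.

Since $p$ is odd, the cycle $z^{\otimes p}$ is invariant under cyclic permutation. So $z^{\otimes p}e_0$ is an equivariant cycle, and so is
\[ Y=P(z^{\otimes p}e_0)=\sum_{i\ge0}y_ie_i,\qquad y_i\in CF_{n+i}(H^{(p)}). \]
By Theorem \ref{package}(b), $y_0$ represents the $p$-th power of the unit, which is $[M]$.

\begin{lemma}\label{lower}
In the Tate complex of $H^{(p)}$, the class of $Y$ has level at least $p\,c(H)$.
\end{lemma}

\begin{proof}
By Theorem \ref{package}(c) and Lemma \ref{isometry}, it is enough to prove the same bound for $z^{\otimes p}e_0$ in the Tate complex of $CF(H)^{\otimes p}$.

Let $\chi\colon CF(H)\to\Lambda$ be the coefficient of $z$ in the chosen orthogonal basis. It vanishes on boundaries. Orthogonality gives
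\begin{equation}\label{chi}
\A(w)\ge p\,c(H)-\nu\big(\chi^{\otimes p}(w)\big)\qquad\text{for all }w\in CF(H)^{\otimes p}.
\end{equation}
The functional $\chi^{\otimes p}$ is invariant under cyclic permutation. It therefore induces a chain map from the Tate complex to $\Lambda\otimes R[u^{-1}]$. The target has zero differential, because the action on $\Lambda$ is trivial and $p=0$ in $\Lambda$.

This map sends $z^{\otimes p}e_0$ to $e_0$, so it sends every homologous cycle to $e_0$. The $e_0$-component $w$ of such a cycle thus has $\chi^{\otimes p}(w)=1$. By \eqref{chi}, $\A(w)\ge p\,c(H)$.
\end{proof}

\subsection{The upper bound}

Write $\beta_j=\beta_j(H^{(p)})$, and for $i\ge0$ put
\[ L_i=c(H^{(p)})+\beta_n+\dots+\beta_{n+i-1}, \]
so that $L_0=c(H^{(p)})$.

\begin{lemma}\label{upper}
The cycle $Y$ is homologous in $CF(H^{(p)})\otimes R$ to a cycle $\sum y_i'e_i$ with $\A(y_i')\le L_i$ for all $i$.
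\end{lemma}

\begin{proof}
We change the components one at a time, and keep the notation $\sum y_ie_i$ for the current cycle.

For $i=0$, choose a cycle $y_0'$ representing $[M]$ with $\A(y_0')=L_0$. Then $y_0-y_0'=\partial w$ for some $w$ of degree $n+1$. Subtracting $\pm\partial_{eq}(we_0)$ replaces $y_0$ by $y_0'$.

Let $i\ge1$, and suppose $\A(y_l)\le L_l$ for all $l<i$. The $e_i$-component of the equation $\partial_{eq}\sum y_le_l=0$ reads
\[ \partial y_i=\pm\sum_{r=1}^{i}\partial_{i-r,r}\,y_{i-r}. \]
The maps on the right are filtered. So $\partial y_i$ is a boundary of degree $n+i-1$ with $\A(\partial y_i)\le L_{i-1}$. By \eqref{depth} there is $y_i'$ with
\[ \partial y_i'=\partial y_i,\qquad\A(y_i')\le L_{i-1}+\beta_{n+i-1}=L_i. \]
The difference $y_i-y_i'$ is a cycle of degree $n+i>n$. By \eqref{hf} it equals $\partial w$ for some $w$. Subtracting $\pm\partial_{eq}(we_i)$ replaces $y_i$ by $y_i'$ and does not change the earlier components.

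The process stops, because $CF_{n+i}(H^{(p)})=0$ for large $i$.
\end{proof}

\subsection{Proof of Proposition \ref{ineq}}\label{ssec-end}

\begin{proof}
In the non-degenerate case, Lemmas \ref{lower} and \ref{upper} give $p\,c(H)\le\max_iL_i$. This is the required inequality.

For general $H$, choose $H_l\to H$ in $C^\infty$ such that $H_l$ and $H_l^{(p)}$ are non-degenerate. The prime $p$ is good for $H_l$ when $l$ is large. The mean indices of the contractible orbits of $H_l^{(p)}$ are bounded independently of $l$. By Lemma \ref{vanish}, the sums for $H$ and for all $H_l$ run over one finite range of degrees. Each term is continuous in the Hamiltonian, so the inequality passes to the limit.
\end{proof}

\section{Proof of Proposition \ref{spread}}\label{sec-spread}

In this section $M$ is any manifold with an admissible pair. If Hamiltonians converge in $C^2$ and their contractible orbits converge, then the values of $\J$ converge. To see this, cap the nearby orbits by attaching thin cylinders to a capping of the limit. In particular the extrema defining $S(H)$ are attained. The set of orbits is non-empty by part (3) below.

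The estimate in (2) rests on the following lemma.

\begin{lemma}\label{index}
There is a constant $C$ such that every capped orbit $\bar x=(x,v)$ of every Hamiltonian $H$ satisfies
\[ \Big|\Delta_H(\bar x)+2\int_{D^2}v^*\rho\Big|\le C\|H\|_2+C. \]
\end{lemma}

\begin{proof}
Write a symplectic matrix as $\Psi=\Psi_++\Psi_-$, the sum of its complex linear and antilinear parts. Then $|\Psi_+\xi|^2-|\Psi_-\xi|^2=|\xi|^2$ for all vectors $\xi$. So $\Psi_+$ is invertible and $\|\Psi_-\Psi_+^{-1}\|\le1$.

For a path $\Psi(t)$ starting at the identity, let $w(\Psi)$ be $1/\pi$ times the total change of $\arg\det\Psi_+(t)$, with the sign chosen to agree with our convention for the index. This is a quasimorphism on the universal cover of $Sp(2n)$, and its homogenization is the mean index \cite{BG92,SZ92}. Hence $w$ differs from the mean index by at most a constant depending on $n$.

Trivialize $TM$ along $x|_{[0,1]}$ by a parallel unitary frame. In this frame the linearized flow solves $\dot\Psi=B\Psi$, where $|B(t)|\le C\|H_t\|_{C^2}$. Taking complex linear parts gives $\dot\Psi_+=B_+\Psi_++B_-\Psi_-$. Therefore
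\[ \Big|\frac{d}{dt}\log\det\Psi_+\Big|=\big|\tr B_++\tr(B_-\Psi_-\Psi_+^{-1})\big|\le C\|H_t\|_{C^2}, \]
and $|w(\Psi)|\le C\|H\|_2$.

The mean index of $\bar x$ is computed in a unitary frame that extends over $v$. We may take it to agree with the parallel frame at $t=0$. The change of frame multiplies $\Psi$ by a path of unitary matrices. By Stokes' theorem for the induced connection on $\det TM$, this changes $w$ by $-2\int v^*\rho$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
(1) By (F4), replacing $H$ by another Hamiltonian with the same time-one map shifts all values of $\J$ by one constant. So the spread is unchanged. The $m$-th iterate of an orbit $x$ has $\J$-value $m\J_H(x)$, which gives the inequality.

(2) We can write
\[ \J_H(x)=-\int_{D^2}v^*\eta+a\int_0^1H(t,x(t))\,dt+\frac b2\Big(\Delta_H(\bar x)+2\int_{D^2}v^*\rho\Big). \]
The loop $x$ has length at most $C\|H\|_2$, so the first term is bounded in absolute value by $D(C\|H\|_2)$. The second is bounded by $a\|H\|_2$. The third is bounded by Lemma \ref{index}.

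(3) Choose non-degenerate $H_l\to H$ in $C^\infty$. By (F1), $H_l$ has a capped orbit $\bar x_l$ of index $n$ and action $c(H_l)$. Its mean index is non-negative, so $\J_{H_l}(x_l)\ge a\,c(H_l)$. A subsequence of the $x_l$ converges to a contractible orbit $x$ of $H$. By continuity and (F2), $\J_H(x)\ge a\,c(H)$. Applying this to $\bar H$ and reversing the resulting orbit gives $y$.
\end{proof}

\section{Proofs of Proposition \ref{positive} and Theorem \ref{robust}}\label{sec-pos}

Let $H$ generate $\phi\ne\id$, and let $\gamma_0$ be as in (F3). Suppose $c_1$ vanishes on $\pi_2(M)$ and $p$ is good for $H$. Adding the inequalities of Proposition \ref{ineq} for $H$ and $\bar H$, and using Lemma \ref{descend}, we obtain
\begin{equation}\label{key}
p\,\gamma_0\le\gamma(\phi^p)+\sum_{j\ge n}\big(\beta_j(\phi^p)+\beta_j(\phi^{-p})\big).
\end{equation}
The right side is computed over $\F_p$, while $\gamma_0$ does not depend on $p$.

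\begin{proof}[Proof of Proposition \ref{positive}]
If $a>0$, Proposition \ref{spread}(3) and (F3) give
\[ S(\phi)\ge a\,\gamma(H)>0. \]

Suppose $a=0$. Then $c_1$ vanishes on $\pi_2(M)$, and $\J$ is a positive multiple of the mean index. Since $\ell(\phi^N)=o(N)$, there is a good prime $p$ with $2\ell(\phi^p)<p\gamma_0$. We claim that $S(\phi^p)>0$.

If not, all contractible orbits of $H^{(p)}$ have the same mean index. By Proposition \ref{spread}(3), this common value is both non-negative and non-positive, so it is zero. The same then holds for $\bar H^{(p)}$. By Lemma \ref{vanish} with $m=0$, the sum in \eqref{key} vanishes. Hence
\[ p\gamma_0\le\gamma(\phi^p)\le\|\phi^p\|_{\rm Hof}\le2\ell(\phi^p), \]
contrary to the choice of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
Apply Proposition \ref{spread}(2) with $(a,b)=(0,1)$ and $D(r)=O(r)$. It shows that the mean indices of any Hamiltonian $K$ are bounded by a constant times $\|K\|_2+1$. By Lemma \ref{vanish}, there is a constant $C_0$ with the following property. For each $\psi$ there is an integer $m(\psi)$ with $0\le m(\psi)\le C_0(\ell(\psi)+1)$ such that, over every $\F_p$,
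\[ \beta_j(\psi)=\beta_j(\psi^{-1})=0\qquad\text{for }j\ge n+m(\psi). \]
Since $\ell(\phi^p)\le p\,\ell(\phi)$, there is an integer $C_1\ge1$, independent of $p$, with $m(\phi^p)\le C_1p$. Put $\delta=\gamma_0/(10C_1)$.

Let $p$ be good for $H$, and suppose $d_{\rm Hof}(\phi^p,\psi)\le\delta$. By bi-invariance, $d_{\rm Hof}(\phi^{-p},\psi^{-1})\le\delta$ as well. Lemma \ref{descend} gives
\begin{gather*}
\gamma(\phi^p)\le\|\psi\|_{\rm Hof}+\delta,\\
\beta_j(\phi^{\pm p})\le\beta_j(\psi^{\pm1})+2\delta,\qquad\beta_j(\psi^{\pm1})\le2\|\psi\|_{\rm Hof}.
\end{gather*}
At most $C_1p$ degrees contribute to the sum in \eqref{key}. The numbers $\beta_j(\psi^{\pm1})$ are non-zero in at most $m(\psi)$ of them. Therefore
\[ p\gamma_0\le\|\psi\|_{\rm Hof}+\delta+4m(\psi)\|\psi\|_{\rm Hof}+4\delta C_1p. \]
By the choice of $\delta$, we have $\delta+4\delta C_1p\le p\gamma_0/2$. It follows that
\[ \frac{p\gamma_0}{2}\le(4C_0+1)\,(\ell(\psi)+1)\,\|\psi\|_{\rm Hof}. \]
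This proves the theorem with $\epsilon=\gamma_0/(8C_0+2)$.
\end{proof}

\section{Application to groups}\label{sec-groups}

\begin{proof}[Proof of Corollary \ref{cor-dist}]
On a finitely generated subgroup, $\ell$ is at most a constant times the word length. So Theorem \ref{main}(1) excludes distorted elements.

A non-abelian nilpotent group contains elements $f,g$ whose commutator $h=[f,g]$ is non-trivial and central. Then $h^{N^2}=[f^N,g^N]$ has length at most $4N$ in the generators $f,g$. So $h$ is distorted, and such a group cannot be a subgroup of $\Ham(M,\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-lattice}]
We use two facts about $\Gamma$. First, it is finitely generated and contains an element $g$ of infinite order with $|g^N|=O(\log N)$ \cite{LMR00}. Second, every normal subgroup of $\Gamma$ is finite or has finite index, and the abelianization of $\Gamma$ is finite \cite{Mar91}.

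Let $\alpha\colon\Gamma\to\Ham(M,\omega)$ be a homomorphism. Then $\ell(\alpha(g)^N)=O(\log N)$, so $\alpha(g)=\id$ by Theorem \ref{main}(2). The kernel of $\alpha$ is thus infinite, and the image is finite. The function $\ell$ is bounded on a finite group. Applying Theorem \ref{main}(2) again shows that the image is trivial.

Now let $\alpha$ take values in $\Symp_0(M,\omega)$. The quotient $\Symp_0/\Ham$ is abelian, by the flux homomorphism. So a subgroup of finite index in $\Gamma$ is mapped into $\Ham(M,\omega)$. This subgroup is again an irreducible non-uniform lattice, so its image is trivial. Hence $\alpha(\Gamma)$ is finite.
\end{proof}

\end{document}
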